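# De-biased Estimation of Directed Spanning Tree Counts in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

The number of spanning trees of a directed graph is a nonsymmetric determinant, and it also gives the number of Euler tours. Subquadratic approximation algorithms are known for undirected graphs, but they rely on symmetry. This paper breaks the quadratic barrier for sparse directed graphs. For any directed graph with $m$ edges and arbitrary positive weights, the spanning tree count is estimated within a factor $e^{\pm\varepsilon}$ in $\widetilde O(m^{3/2}\varepsilon^{-2/3})$ operations. The cost falls to $\widetilde O(m+(mn/\varepsilon)^{2/3})$ on $n$ vertices when the weights are polynomially bounded and the graph is Eulerian or has polynomial hitting times. The estimator carries functional de-biasing from high-dimensional regression to the diagonal of a matrix inverse. Two further tools are developed: sparse Schur complements of Eulerian graphs, and a contraction scheme that removes exponentially long hitting times. The results are applied to Euler tours and to diagonally dominant matrices.

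# 1 Introduction

## 1.1 Motivation and Background

The spanning trees of a directed graph that point toward a given root are counted by a minor of its Laplacian (Tutte, 1948). The same minor counts Euler tours (van Aardenne-Ehrenfest and de Bruijn, 1951), and thereby measures how many genomes are consistent with a set of short reads (Kingsford et al., 2010). Exact evaluation on $n$ vertices takes about $n^\omega$ operations, where $\omega<2.372$ is the matrix multiplication exponent.

For undirected graphs, approximation is much cheaper. At constant accuracy and up to lower-order factors, Durfee et al. (2017b) obtained time $n^2$, Chu et al. (2018) obtained $m+n^{15/8}$, Liu et al. (2025) obtained $m^{3/2}$, and Li and Yang (2026) obtained $m+n^{3/2}$. These methods are built on the link between spanning trees and effective resistances, which requires symmetry.

For directed graphs, linear systems can be solved in nearly linear time when they are not too ill-conditioned (Cohen et al., 2016, 2017, 2018). Computing the $n$ pivots one at a time then gives the determinant in time $\widetilde O(mn)$. To our knowledge no subquadratic algorithm has been published, even for Eulerian graphs of bounded degree. General directed graphs add a second difficulty. Their hitting times can be exponential in $n$ with unit weights, and then the fast solvers lose their guarantees.

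The goal of this paper is to overcome both difficulties.

## 1.2 Problem Formulation

Let $G$ be a directed graph with $n$ vertices, $m\ge n$ edges and weights $w_e>0$. Loops are discarded and parallel edges are merged. For $e=(u,v)$ put $b_e=e_u-e_v$. The Laplacian is $L=\sum_{e=(u,v)}w_e\,e_ub_e^\top$.

Fix a root that is reachable from every vertex. The *reduced Laplacian* $K$ is $L$ without the row and column of the root. The matrix-tree theorem states that

$$\mathcal T(G):=\sum_{T}\prod_{e\in T}w_e=\det K, \tag{1}$$

where $T$ ranges over the spanning trees directed toward the root. The problem is to estimate $\log\mathcal T(G)$ with additive error $\varepsilon\in(0,1)$.

The graph is *Eulerian* if $L^\top\mathbf 1=0$. In that case

$$U_L:=\tfrac12(L+L^\top)=\tfrac12\sum_ew_eb_eb_e^\top ,$$

and $n\mathcal T(G)$ is the product of the nonzero eigenvalues of $L$.

## 1.3 Methods and Main Results

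The starting point is the functional de-biased estimator of Guo et al. (2016). To estimate an inner product, they correct a sparse plug-in along two projection directions. The bias that remains consists of products of two errors, controlled mainly by pairing an $\ell_1$ bound with an $\ell_\infty$ bound.

Here that idea is used twice. The log-determinant is first reduced to traces of resolvents. Each diagonal entry of a resolvent is approximated with one left and one right direction, which leaves a product of two residuals. The sum of these remainders is itself a sum of inner products. It is estimated by a second sparse plug-in with an unbiased correction.

The resulting running times are

$$\widetilde O\big(m+(mn/\varepsilon)^{2/3}\big)\qquad\text{and}\qquad \widetilde O\big(m^{3/2}\varepsilon^{-2/3}\big).$$

The first holds for polynomially bounded weights when the graph is Eulerian or has polynomial hitting times. The second holds for every directed graph and has no dependence on the weights. On sparse graphs at constant accuracy, the exponents are $4/3$ and $3/2$.

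## 1.4 Organization of the Paper

Section 2 constructs the estimators, and Section 3 states their guarantees. Section 4 gives two applications. The theorems are proved in Section 5, and the supporting lemmas in Section A.

## 1.5 Notation and Definitions

For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_\infty$ denote the spectral norm, the Frobenius norm and the largest absolute row sum, and $\langle A,B\rangle=\operatorname{tr}(A^\top B)$. The symbol $\le$ is entrywise and $\preceq$ is the semidefinite order. Let $\Pi=I-\mathbf 1\mathbf 1^\top/n$.

For Eulerian Laplacians, $L'\approx_\delta L$ means that

$$|x^\top(L'-L)y|\le\delta\,(x^\top Lx)^{1/2}(y^\top Ly)^{1/2}\quad\text{for all }x,y.$$

Two such approximations compose with error $(1+\delta)(1+\delta')-1$.

Suppose $A$ has nonpositive off-diagonal entries and nonnegative row and column sums. Its *bordering*

$$A^{\flat}=\begin{pmatrix}A&-A\mathbf 1\\-\mathbf 1^\top A&\mathbf 1^\top A\mathbf 1\end{pmatrix}$$

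is an Eulerian Laplacian with reduced Laplacian $A$.

Time is counted in exact operations on real numbers. The notation $\widetilde O$ hides powers of the logarithms of $n$, of inverse accuracies, and of the parameter $W$ where it appears. High probability means at least $1-n^{-c}$ for any fixed $c$. The letter $C$ denotes constants that may change between uses.

# 2 Estimation Methods

## 2.1 Estimation of the Resolvent Trace

Let $L$ be Eulerian, $M=I+L$ and $Q=M^{-1}$. Then $Q$ is doubly stochastic. For any vectors $x$ and $y$,

$$Q_{vv}=x(v)+y^\top(e_v-Mx)+(e_v-M^\top y)^\top Q\,(e_v-Mx). \tag{2}$$

The three terms are a plug-in, a correction along $y$, and a product of residuals.

Fix an integer $t\ge1$ and put $\lambda=1/t$. A screening step (Lemma 1) finds sets $S_v\ni v$ with

$$\max\{Q_{uv},Q_{vu}\}\le\lambda\quad\text{for all }u\notin S_v. \tag{3}$$

Let $x_v=(M_{S_vS_v})^{-1}e_v$ and $y_v=(M_{S_vS_v}^\top)^{-1}e_v$, extended by zero. Let $R$ and $P$ have columns $r_v=e_v-Mx_v$ and $p_v=e_v-M^\top y_v$. The residual $r_v$ vanishes on $S_v$, so the plug-in already contains its correction, and (2) gives

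$$\operatorname{tr}Q=\sum_vx_v(v)+\operatorname{tr}Y,\qquad Y=P^\top QR. \tag{4}$$

The remainder is at most $n\lambda$, which is still too large to ignore. To estimate it, put $Q_j=(I+2^{-j}L)^{-1}$. The resolvent identity reads $2^{-j}Q_j-2^{-j-1}Q_{j+1}=2^{-j-1}Q_jQ_{j+1}$. Hence $Q_j\le2^jQ$, and

$$Y=\sum_{j=0}^{J-1}2^{-j-1}B_j^\top\Gamma_j+2^{-J}P^\top Q_JR,\qquad B_j=Q_j^\top P,\quad\Gamma_j=Q_{j+1}R. \tag{5}$$

Take $J=\lceil\log_2(2nt)\rceil$ and $\delta^2=n/(4mt)$. Section 5.1 constructs matrices with $\widetilde O(mt)$ nonzero entries such that

$$\|\widehat B_j-B_j\|\le2\delta\,2^{j/2},\qquad\|\widehat\Gamma_j-\Gamma_j\|\le2\delta\,2^{(j+1)/2}. \tag{6}$$

The plug-in for $Y$ is $Z=\sum_j2^{-j-1}\widehat B_j^\top\widehat\Gamma_j$, kept in factored form.

Finally, let $H$ be a $t\times n$ matrix with independent columns, each containing one random sign in a uniformly random row (Charikar et al., 2002). The estimator is

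$$\widehat{\operatorname{tr}}\,Q=\sum_vx_v(v)+\operatorname{tr}Z+\operatorname{tr}\big(H(Y-Z)H^\top\big). \tag{7}$$

**Remark 1.** Local solutions with nonnegative residuals are familiar from Andersen et al. (2006). Subtracting a known matrix before applying the estimator of Hutchinson (1989) is also standard; Meyer et al. (2021) subtract one of low rank. The gain in (7) comes from the product form (5), in which a small spectral error in one factor multiplies a small Frobenius norm in the other.

## 2.2 Estimation of $\mathcal T(G)$ for Eulerian Graphs

For a step $h>0$ and an integer $q$, put $s_i=e^{ih}$. The estimator of $\log\mathcal T(G)$ is the quadrature sum

$$-\log n+h\sum_{|i|\le q}\Big[\frac{(n-1)s_i}{s_i+1}+1-\widehat{\operatorname{tr}}\,(I+L/s_i)^{-1}\Big]. \tag{8}$$

A graph with moderate hitting times becomes Eulerian after its rows are rescaled and bordered (Lemma 4), so (8) covers it as well.

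## 2.3 Estimation of $\mathcal T(G)$ for General Graphs

Long hitting times are caused by sets in which the random walk is trapped. Such sets are contracted, and each contraction is charged to a ratio of two Eulerian determinants. Between operations, the weights leaving each non-root vertex are normalized to sum to one. Rescaling a row changes $\det K$ by a known factor, which is always recorded.

With $m$ the initial number of edges, set

$$\eta=\frac{\varepsilon}{100m^2},\qquad\Lambda=\frac{8m^2}{\eta^2},\qquad b=\lceil\log_2m\rceil+4,\qquad\alpha=\Lambda^{-b^2-1},\qquad k=\sqrt m .$$

Some non-root vertices are designated as *marks*. For a set $\Omega$ of non-root vertices, let $K_\Omega$ be $K_{\Omega\Omega}$ with $\alpha$ added to the diagonal at the marks, and let $N_\Omega=K_\Omega^{-1}$. The following terms are used.

- A *flow on $\Omega$* is a vector $z>0$ with $\mathbf 1\le K_\Omega^\top z\le3\cdot\mathbf 1$. An edge $(u,v)$ with $u\in\Omega$ *carries* $z_uw_{uv}$.
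- A *$j$-cluster* is a connected component, ignoring directions, of the edges inside $\Omega$ that carry at least $\Lambda^j$.
- A mark $c$ is *deep* if $z_c\ge\Lambda^b$, and *very deep* if $z_c\ge\Lambda^{b^2}$.

When a deep mark exists, a *collapse* is performed as follows. Let $E_j$ count the edges, whatever they carry, with both ends in one $j$-cluster that contains a deep mark. Choose $2\le j\le b-1$ with $E_{j-1}\le2E_j$. Then, for each $(j-1)$-cluster $S$ containing a deep mark:

1. Multiply the weights leaving each $u\in S$ by $z_u$, and put $A=\operatorname{diag}(z_S)K_S$.
2. Contract each $j$-cluster in $S$ that contains a deep mark to a single mark. Let $A'$ result from summing the corresponding rows and columns of $A$.
3. Record the factor $\det A/\det A'$ for later evaluation, and renormalize.

Table 1 gives the full procedure.

**Table 1: Estimation of $\mathcal T(G)$ for a general directed graph.**

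| Step | Operation |
|---|---|
| 0 | Mark all non-root vertices. Repeat Steps 1 and 2 while the number $r$ of marks is positive. |
| 1 | **Local search.** For each mark $c$ in turn, set $\Omega=\{c\}$ and repeat (a)–(c). |
| 1(a) | Let $s$ be the number of edges inside $\Omega$ and $i=\lfloor\log_2(s+1)\rfloor$. If $s\ge k/r$, go to the next mark. |
| 1(b) | Compute a flow $z$ on $\Omega$. If $z_c\ge\Lambda^{b(i+1)}$, collapse, call the new mark $c$, and restart from $\Omega=\{c\}$. |
| 1(c) | Otherwise choose an edge $(v,u)$ leaving $\Omega$ with $N_\Omega(c,v)w_{vu}\ge1/(4m)$. If $u$ is the root or a mark, go to the next mark. If not, add $u$ to $\Omega$. |
| 2 | **Global step.** Compute a flow on all non-root vertices. Let $r'$ count the $(b-1)$-clusters containing a very deep mark. If $r'\ge3r/4$, collapse. Otherwise keep one very deep mark in each of these clusters and unmark all other vertices. |
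| 3 | **Output.** Estimate the remaining $\det K$ and the recorded factors, and multiply them. |

**Remark 2.** The contraction is related to the aggregation of nearly decomposable chains (Simon and Ando, 1961) and to cycle contraction for optimum branchings (Edmonds, 1967). Unlike classical aggregation, it needs no gap between the flow inside a set and the flow across its boundary. The larger set $S$ supplies the correction.

# 3 Theoretical Analysis

## 3.1 Eulerian Graphs and Bounded Hitting Times

Two alternative assumptions are considered, each with a known $W\ge2$.

(A1) $L$ is Eulerian and $W^{-1}\Pi\preceq U_L\preceq W\Pi$.

(A2) $\max_uK_{uu}\le W$ and $\|K^{-1}\|_\infty\le W$.

Every connected Eulerian graph with weights in $[1/w,w]$ satisfies (A1) with $W=2n^2w$. In (A2), $\|K^{-1}\|_\infty$ is the largest expected time for the walk with jump rates $w_e$ to reach the root.

**Theorem 1.** *Let $L$ be an Eulerian Laplacian with at most $m$ edges, $n\le m\le n^2$, and entries at most $W$. Let $1\le t\le n^C$. The estimator (7) can be computed in time $\widetilde O(mt)$. For any $0<a<1$, with probability at least $1-a-n^{-c}$,*

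$$\big|\widehat{\operatorname{tr}}\,Q-\operatorname{tr}Q\big|\le C\log(2nt)\,\frac{n}{\sqrt{a\,m\,t^3}} .$$

At the same cost, the worst-case error of Hutchinson's estimator is of order $\sqrt{n/t}$. The faster decay in $t$ leads to the next result.

**Theorem 2.** *Under (A1) or (A2), $\log\mathcal T(G)$ can be estimated within $\varepsilon$, with high probability, in time $\widetilde O(m+(mn/\varepsilon)^{2/3})$.*

## 3.2 General Graphs

The last theorem needs neither assumption.

**Theorem 3.** *For every directed graph with positive weights in which the root is reachable from all vertices, the procedure in Table 1 estimates $\log\mathcal T(G)$ within $\varepsilon$, with high probability, in time $\widetilde O(m^{3/2}\varepsilon^{-2/3})$. The hidden factors depend only on $\log(m/\varepsilon)$.*

At constant accuracy this is subquadratic in $n$ whenever $m\le n^{4/3-\gamma}$ for a fixed $\gamma>0$. The theorems count real operations rather than bit operations. No lower bound is proved, and whether nearly linear time is possible remains open.

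# 4 Applications

## 4.1 Euler Tours

A connected unweighted Eulerian graph with out-degrees $d_v$ has $\mathcal T(G)\prod_v(d_v-1)!$ Euler tours. By Theorem 2, their number can be approximated within $e^{\pm\varepsilon}$ in time $\widetilde O(m+(mn/\varepsilon)^{2/3})$. For bounded degrees this is $\widetilde O(n^{4/3}\varepsilon^{-2/3})$.

## 4.2 Diagonally Dominant Matrices

Let $X=D-A_-+A_+$ be a row diagonally dominant matrix with $m$ nonzero entries. Here $D$ is its positive diagonal and $A_\pm\ge0$ are its off-diagonal parts. Suppose $X^\circ=D-A_--A_+$ is nonsingular, as it is under strict dominance. Then

$$\det\begin{pmatrix}D-A_-&-A_+\\-A_+&D-A_-\end{pmatrix}=\det X^\circ\cdot\det X .$$

The block matrix and $X^\circ$ are nonsingular reduced Laplacians. Theorem 3 therefore approximates $\det X$ within $e^{\pm\varepsilon}$ in time $\widetilde O(m^{3/2}\varepsilon^{-2/3})$, with no symmetry and no bound on the condition number.

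# 5 Proofs

We assume $\varepsilon\ge n^{-3}$ and $\log W\le n$, since otherwise Gaussian elimination meets the stated bounds. The following published results are used. The first three hold under (A1) with high probability.

(F1) For $y\perp\mathbf 1$, a vector within $\zeta\|y\|_2$ of $L^+y$ can be computed in time $\widetilde O(m)$, with polylogarithmic dependence on $1/\zeta$ (Cohen et al., 2018).

(F2) An Eulerian Laplacian $L'\approx_\delta L$ with $\widetilde O(n\delta^{-2})$ edges can be computed in time $\widetilde O(m+n\delta^{-2})$ (Cohen et al., 2017).

(F3) All the numbers $b_e^\top U_L^+b_e$ can be estimated within a factor two in time $\widetilde O(m)$ (Spielman and Srivastava, 2011).

(F4) Let $X_i$ be independent centered $n\times n$ matrices with $\|X_i\|\le a$. If $\|\sum\mathbb EX_iX_i^\top\|$ and $\|\sum\mathbb EX_i^\top X_i\|$ are at most $\sigma^2$, then $\mathbb P(\|\sum X_i\|\ge x)\le2n\exp\{-x^2/(2\sigma^2+2ax/3)\}$ (Tropp, 2012).

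(F5) Let $f$ be analytic in $|\operatorname{Im}x|<a$ and decay uniformly there, with $\int|f|\le B$ on each horizontal line. Then $|h\sum_{i\in\mathbb Z}f(ih)-\int_{\mathbb R}f|\le2B/(e^{2\pi a/h}-1)$ (Trefethen and Weideman, 2014).

The cited running times may contain logarithms of the ratio of edge weights. Under (A1) these are harmless. Round all weights down to multiples of $\zeta$, and restore balance by edges to or from one fixed vertex. This adds at most $n$ edges and changes $L$ by at most $5n^2\zeta$ in norm, so it is a $5n^2\zeta W$-approximation. We round in this way, with negligible error, before each call and after each use of (F2).

Suppose $A$ can be bordered, has entries at most $W$, and at every index has row sum plus column sum at least $1/2$. Then the undirected graph of $A^\flat$ contains a spanning star with weights at least $1/2$. Hence $A^\flat$ satisfies (A1) with a parameter polynomial in $nW$, and (F1) solves systems in $A$ and $A^\top$. Residuals can be checked, so repetition makes failure negligible even for small systems.

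## 5.1 Proof of Theorem 1

Three lemmas are needed. Their proofs are in Section A.

**Lemma 1.** *In time $\widetilde O(mt)$ one can find sets $S_v\ni v$ such that each vertex lies in $\widetilde O(t)$ of them and (3) holds with high probability.*

**Lemma 2.** *Under (3), $R$ and $P$ are nonnegative with column sums at most one. Moreover $QR\le Q$ and $Q^\top P\le Q^\top$, and all entries of $QR$ and $Q^\top P$ are at most $\lambda$.*

**Lemma 3.** *Let $L$ satisfy (A1), let the vertices be partitioned into $F$ and $T\neq\emptyset$, and let $\operatorname{Sc}(L)=L_{TT}-L_{TF}L_{FF}^{-1}L_{FT}$. For $n^{-C}\le\delta\le1/2$, an Eulerian Laplacian $\widehat S\approx_\delta\operatorname{Sc}(L)$ with $\widetilde O(n\delta^{-2})$ edges can be computed with high probability in time $\widetilde O(m+n\delta^{-2})$.*

**Local solves.** By Lemma 1, the sets $S_v$ are incident to $\widetilde O(mt)$ edges in total. So $R$ and $P$ have $\widetilde O(mt)$ nonzero entries, and (F1) computes them and the $x_v(v)$ in that time to any inverse polynomial accuracy.

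Subtract the error bound from each computed entry of $R$ and $P$, and truncate at zero. The results lie between zero and the exact matrices, so they satisfy Lemma 2. If their entrywise error is $\zeta$, then $\operatorname{tr}Y$ changes by at most $2n\zeta$. From now on $R$ and $P$ denote these computed matrices.

**Construction of (6).** Lemma 2 and $Q_j\le2^jQ$ show that $Q_jR$ has entries at most $2^j\lambda$, column sums at most one, and row sums at most $2^j$. The same holds for $Q_j^\top P$. Therefore

$$\|B_j\|_F^2\le2^j\lambda n,\qquad\|\Gamma_j\|_F^2\le2^{j+1}\lambda n. \tag{9}$$

Let $M_j=Q_j^{-1}$. One approximate solve gives $z$ such that $M_jz-R\mathbf 1$ has entries in $[1/2,3/2]$. Then $1/2\le z_u\le2^j+3/2$. With $D_z=\operatorname{diag}(z)$, form

$$A=\begin{pmatrix}M_jD_z&0&-R\\-D_z&D_z&0\\0&0&I\end{pmatrix}.$$

Its row sums are $(M_jz-R\mathbf 1,\,0,\,\mathbf 1)$ and its column sums are $(0,\,z,\,\mathbf 1-R^\top\mathbf 1)$. Thus Lemma 3 applies to $A^\flat$, with $F$ the first block. On the second and third blocks, the Schur complement equals

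$$\begin{pmatrix}D_z&-Q_jR\\0&I\end{pmatrix}.$$

Apply the definition of $\approx_\delta$ with $x$ supported on the second block and $y$ on the third. The corresponding block of $-\widehat S$ is then within $\delta\max_uz_u^{1/2}\le2\delta2^{j/2}$ of $Q_jR$ in spectral norm. Replacing $(L,R)$ by $(L^\top,P)$ handles $Q_j^\top P$. This proves (6), at cost $\widetilde O(mt+n\delta^{-2})=\widetilde O(mt)$.

**Error.** Dropping the index $j$,

$$B^\top\Gamma-\widehat B^\top\widehat\Gamma=(B-\widehat B)^\top\Gamma+B^\top(\Gamma-\widehat\Gamma)-(B-\widehat B)^\top(\Gamma-\widehat\Gamma).$$

By (6) and (9), its Frobenius norm is at most $2^{j+1/2}(4\delta\sqrt{\lambda n}+4\delta^2\sqrt n)$. Also $\delta\le\sqrt\lambda/2$. The last term of (5) has entries at most $2^{-J}$, so its Frobenius norm is at most $1/(2t)\le\delta\sqrt{\lambda n}$. Summing gives

$$\|Y-Z\|_F\le(5J+1)\,\delta\sqrt{\lambda n}=\frac{(5J+1)\,n}{2t\sqrt m}. \tag{10}$$

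For a fixed matrix $E$,

$$\operatorname{tr}(HEH^\top)-\operatorname{tr}E=\sum_{u<v}(E_{uv}+E_{vu})(H^\top H)_{uv}.$$

The variables $(H^\top H)_{uv}$ are centered and uncorrelated, with variance $1/t$. The variance of the sum is therefore at most $2\|E\|_F^2/t$. The error bound follows from (4), (10) and Chebyshev's inequality.

**Cost.** The traces in (7) require only $\langle\widehat B_j,\widehat\Gamma_j\rangle$, $\langle\widehat B_jH^\top,\widehat\Gamma_jH^\top\rangle$ and $\langle PH^\top,QRH^\top\rangle$. Multiplication by $H^\top$ takes one pass over the nonzero entries. The last inner product takes $t$ solves, whose errors can be made negligible. The total is $\widetilde O(mt)$. ∎

## 5.2 Proof of Theorem 2

Assume (A1). Each nonzero eigenvalue $\mu$ of $L$ has $\operatorname{Re}\mu\ge1/W$ and $|\mu|\le2W$. Moreover

$$\log\mu=\int_{\mathbb R}f_\mu(x)\,dx,\qquad f_\mu(x)=\frac{e^x}{e^x+1}-\frac{e^x}{e^x+\mu}.$$

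If $|\operatorname{Im}x|\le\pi/4$, the angle between $e^x$ and $\mu$ is at most $3\pi/4$. Hence $|f_\mu(x)|\le CW^2e^{-|\operatorname{Re}x|}$ in this strip.

Let $\ell=\log(nW/\varepsilon)$, $h=1/(C\ell)$ and $q=\lceil C\ell/h\rceil$. Note that $\operatorname{tr}(I+L/s)^{-1}=1+\sum_\mu s/(s+\mu)$. By (F5) and the decay of $f_\mu$, the sum (8) with exact traces is within $\varepsilon/2$ of $\log\mathcal T(G)$.

Apply Theorem 1 at each of the $O(\ell^2)$ nodes, with $a=1/(20q+10)$ and

$$t=\Big\lceil\big(\ell^Cn^2/(m\varepsilon^2)\big)^{1/3}\Big\rceil .$$

The additional error is at most $\varepsilon/2$ with probability at least $0.8$. The time is $\widetilde O(mt)=\widetilde O(m+(mn/\varepsilon)^{2/3})$. The median of $O(\log n)$ runs succeeds with high probability.

The case (A2) follows from the next lemma, which is the scaling argument of Cohen et al. (2016) and Ahmadinejad et al. (2019).

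**Lemma 4.** *Under (A2), a vector $z>0$ with $\mathbf 1\le K^\top z\le3\cdot\mathbf 1$ can be computed with high probability in time $\widetilde O(m)$. Its entries are at most $3nW$.*

The matrix $A=\operatorname{diag}(z)K$ has nonnegative row sums and column sums at least one. The first part applies to $A^\flat$, and $\det K=\det A/\prod_uz_u$. ∎

## 5.3 Proof of Theorem 3

Write $A/D$ for the matrix obtained by summing the rows, and the columns, indexed by $D$. The *walk of $A$* is the continuous-time chain with generator $-A$, killed at rates $A\mathbf 1$.

**Lemma 5.** *Let $K$ be a nonsingular reduced Laplacian. Let $A$ be $K_{SS}$ plus a nonnegative diagonal matrix, and suppose $A^\top\mathbf 1\ge0$. Let $\eta\le1/2$, and let $D\subseteq S$ be connected, ignoring directions, by edges of weight at least $2n\eta^{-2}\,\mathbf 1^\top A\mathbf 1$.*

*(i) For $u,v\in D$, the walk of $A$ started at $u$ hits $v$ with probability at least $1-\eta$. The same holds for $A^\top$.*

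*(ii) The determinants satisfy*

$$\Big|\log\frac{\det K}{\det(K/D)}-\log\frac{\det A}{\det(A/D)}\Big|\le6n\eta .$$

Two properties of a flow $z$ on $\Omega$ are used repeatedly. First, $z_v\ge N_\Omega(u,v)$ for all $u,v\in\Omega$. Second, $z^\top K_\Omega\mathbf 1\le3n$, so the edges leaving $\Omega$ carry at most $3n<\Lambda$ in total.

**Accuracy of the collapses.** A deep mark has an outgoing edge carrying at least $\Lambda^b/n\ge\Lambda^{b-1}$, and this edge must lie inside $\Omega$. Hence $m\ge E_1\ge\dots\ge E_{b-1}\ge1$. Since $2^{b-2}>m$, a suitable $j$ exists.

The matrix $A=\operatorname{diag}(z_S)K_S$ has column sums at least one. Each edge from $S$ to $\Omega\setminus S$ carries less than $\Lambda^{j-1}$, so

$$\mathbf 1^\top A\mathbf 1\le m\Lambda^{j-1}+3n\le4m\Lambda^{j-1}.$$

By the choice of $\Lambda$, Lemma 5 applies to each $j$-cluster in $S$. Its hypotheses persist when another cluster is contracted, so the ratios telescope to $\det A/\det A'$. At most $n$ clusters are ever contracted, and their total error is at most $6n^2\eta\le\varepsilon/16$.

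A collapse deletes at least $E_j\ge E_{b-1}$ edges, while its sets $S$ contain $E_{j-1}\le2E_j$ edges. If $m_1,m_2,\dots$ are the edge counts of all sets $S$ used during the procedure, it follows that

$$\sum_im_i\le2m. \tag{11}$$

**Conditioning.** Let $\tau\ge1$ bound the expected time to hit a mark or the root from any vertex. Initially $\tau=1$. A collapse changes the edges of surviving unmarked vertices only by redirecting some of them into marks. It therefore increases neither $\tau$ nor the number of marks.

The walk of $K_\Omega$ is killed with probability at least $\alpha/2$ at each visit to a mark. Its expected lifetime thus satisfies

$$\|N_\Omega\|_\infty\le4\tau/\alpha. \tag{12}$$

Now suppose Step 2 unmarks vertices, and consider the walk killed at rate $\alpha$ at the old marks. It is killed at $c$ with probability at most $\alpha z_c$. So, except with probability $n/\Lambda$, it reaches the root or a very deep mark alive. From a very deep mark it hits the retained mark of its cluster with probability at least $1-\eta$. This is Lemma 5(i), with $S$ the set of all non-root vertices and rows scaled by $z$.

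Hence, in one lifetime, the walk hits a retained mark or the root with probability at least $1/2$. Restarting it wherever it is killed shows that $\tau$ may be replaced by $8\tau/\alpha$.

Each unmarking multiplies $r$ by less than $3/4$, so there are $O(\log n)$ of them. Thus $\log\tau$ stays polylogarithmic in $m/\varepsilon$. By (12) and Lemma 4, a flow on a set with $s$ internal edges costs $\widetilde O(s+|\Omega|)$. So does an accurate row of $N_\Omega$. When no marks remain, (A2) holds with $W=2\tau$.

**Progress of the local search.** In Step 1(c), $c$ is the only mark in $\Omega$, and the walk from $c$ is killed there with probability $\alpha N_\Omega(c,c)\le1/\Lambda$. Some edge is therefore the exit edge with probability at least $1/(2m)$. An approximate row of $N_\Omega$ suffices to choose an edge as required.

Let $(v,u)$ be the chosen edge, and let $z'$ be a flow on any $\Omega'\supseteq\Omega$. Put $\Omega_0=\Omega\setminus\{c\}$. The flow inequalities give $z'^\top_{\Omega_0}K_{\Omega_0}\ge z'_c\,w_{c,\Omega_0}$. Also $w_{c,\Omega_0}K_{\Omega_0}^{-1}$ is the restriction of $N_\Omega(c,\cdot)/N_\Omega(c,c)$ to $\Omega_0$. Consequently

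$$z'_vw_{vu}\ge z'_c\,\frac{N_\Omega(c,v)w_{vu}}{N_\Omega(c,c)}\ge\frac{z'_c}{4m\Lambda^{b(i+1)}}, \tag{13}$$

where $i$ is the index in force when the edge was chosen.

Suppose a search ends in a collapse with $s$ edges and index $i$. Then $i\ge1$, because $z_c\le3$ when $\Omega=\{c\}$. Let $\Omega^*$ be the first set in this search with index $i$. It contains at least $2^i-1\ge s/2$ edges, and it is connected by edges chosen at smaller indices. By (13), each of those edges carries at least $\Lambda^b/(4m)\ge\Lambda^{b-1}$. So $\Omega^*$ lies in the $(b-1)$-cluster of $c$, and the collapse deletes at least $s/2$ edges.

**Progress of the global step.** Step 1 leaves the number $r$ of marks unchanged. Let $c$ be very deep in Step 2, and consider its last search.

A later collapse at another mark may have absorbed the head of a chosen edge. In that case, cut the search at the first such edge. That edge now leads to another mark, and the matrices $K_\Omega$ used up to that point are unchanged.

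Since $i+1\le b-1$ throughout, (13) shows that every chosen edge of this search carries at least $\Lambda^{b-1}$ in the global flow. In particular, none of them leads to the root. Hence the $(b-1)$-cluster of $c$ contains another mark or at least $k/r$ edges.

If $r'\ge3r/4$, at most $r-r'\le r/4$ of the $r'$ clusters contain two or more marks. At least $r/2$ of them therefore contain $k/r$ or more edges each, and the collapse deletes at least $k/2$ edges. It follows that Steps 1 and 2 are executed $O(m/k+\log n)$ times.

**Cost of the loop.** Store the edges at each vertex in balanced search trees, ordered by neighbour and by weight. Keep one scale factor and one total for the outgoing weights of each vertex. To merge two vertices, move the edges of the one whose original vertices have smaller total degree. Each edge moves $O(\log m)$ times, so all contractions cost $\widetilde O(m)$.

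The edges inside $\Omega$ are maintained by $O(|\Omega|)$ lookups per added vertex. The heaviest edge from a vertex out of $\Omega$ is found by skipping its internal edges. Since $|\Omega|\le s+1$, one pass through (a)–(c) costs $\widetilde O(s+1)$.

Each added vertex increases $s$. A search ending in a collapse therefore costs $\widetilde O(s^2)$ with $s<k$, and it deletes at least $s/2$ edges. All such searches cost $\widetilde O(km)$. The other searches in one execution of Step 1 cost $\widetilde O(r(1+k/r)^2)=\widetilde O(m)$, as does Step 2. The loop costs $\widetilde O(km+m^2/k)=\widetilde O(m^{3/2})$ in total.

**Cost of the output.** Each recorded matrix $A$ or $A'$ has $O(m_i)$ nonzero entries, nonnegative row sums, column sums at least one, and entries at most $Cn^2\tau/\alpha$. Its bordering therefore satisfies (A1) with $\log W$ polylogarithmic in $m/\varepsilon$.

If $m_i\le\sqrt m$, compute the ratios of consecutive leading principal minors with one solve each. This has negligible error and costs $\widetilde O(m_i^2)$. By (11), these costs sum to $\widetilde O(m^{3/2})$.

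If $m_i>\sqrt m$, use Theorem 2 with accuracy $\varepsilon m_i/(16m)$. By (11), the errors sum to at most $\varepsilon/4$. The costs sum to

$$\sum_i\widetilde O\big((m\,m_i/\varepsilon)^{2/3}\big)\le\widetilde O\big((m/\varepsilon)^{2/3}\,m^{-1/6}\big)\sum_im_i=\widetilde O(m^{3/2}\varepsilon^{-2/3}).$$

Finally, Theorem 2 estimates the remaining $\log\det K$ within $\varepsilon/4$ in time $\widetilde O(m^{4/3}\varepsilon^{-2/3})$. The total error is below $\varepsilon$, and a union bound completes the proof. ∎

# A Supplementary Proofs

**Proof of Lemma 1.** We use the bit-testing sketch of Cormode and Muthukrishnan (2005). Hash the vertices independently into $8t$ buckets. For each bucket and each bit of the vertex labels, split the bucket in two according to that bit. Multiply $Q$ by the indicator of each part, with entrywise error below $\lambda/4$. This gives the mass of every row of $Q$ on every part. For each row and bucket, form a label by choosing the heavier part at each bit.

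Suppose $Q_{uv}>\lambda$. Row $u$ sums to one, so with probability at least $3/4$ its remaining mass in the bucket of $v$ is at most $\lambda/2$. The label formed is then $v$.

Repeat $O(\log n)$ times, and do the same for $Q^\top$. Let $C_u$ consist of $u$ and all labels formed for row $u$, and put $S_v=\{u:v\in C_u\}$. Then (3) holds with high probability, $|C_u|=\widetilde O(t)$, and $\widetilde O(t)$ solves are used. ∎

**Proof of Lemma 2.** The inverse of $M_{S_vS_v}$ is nonnegative, so $x_v\ge0$. The residual $r_v$ vanishes on $S_v$. It is nonnegative elsewhere because $M$ has nonpositive off-diagonal entries. Also $\mathbf 1^\top r_v=1-\mathbf 1^\top x_v\le1$.

Let $g=Qr_v=Qe_v-x_v$, so that $0\le g\le Qe_v$. Outside $S_v$, (3) gives $g\le\lambda$. If $g$ attains its maximum at $u\in S_v$, then $0=(Mg)(u)\ge g(u)$. Hence $g\le\lambda$ everywhere. Transposition gives the claims for $P$. ∎

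**Proof of Lemma 3.** The undirected version is due to Durfee et al. (2017a). Eulerian elimination and its partial form appear in Cohen et al. (2018) and Peng and Song (2022). The sampling rule below is adapted from Kyng and Sachdeva (2016).

*Stability.* We first show that, for $\xi\le1/4$,

$$L'\approx_\xi L\quad\Longrightarrow\quad\operatorname{Sc}(L')\approx_{2\xi}\operatorname{Sc}(L). \tag{14}$$

A statement of this kind is also in Ahmadinejad et al. (2020).

Write $S=\operatorname{Sc}(L)$ and $S'=\operatorname{Sc}(L')$. Extend $x,y\in\mathbb R^T$ to $\bar x,\bar y$ with $(L^\top\bar x)_F=0$ and $(L'\bar y)_F=0$. Then

$$x^\top(S'-S)y=\bar x^\top(L'-L)\bar y,\qquad\bar x^\top L\bar x=x^\top Sx,\qquad\bar y^\top L'\bar y=y^\top S'y .$$

With $\xi'=\xi/\sqrt{1-\xi}$, this gives $|x^\top(S'-S)y|\le\xi'(x^\top Sx)^{1/2}(y^\top S'y)^{1/2}$. Taking $x=y$ shows that $(y^\top S'y)^{1/2}\le(1+\xi')(y^\top Sy)^{1/2}$. Since $\xi'(1+\xi')\le2\xi$, (14) follows.

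*Partial elimination.* Let $d_c=L_{cc}$ and

$$L^\sharp=L-\sum_{c\in F}\frac{Le_ce_c^\top L}{4d_c}=L+\sum_{c\in F}\ \sum_{e\text{ into }c}\ \sum_{f\text{ out of }c}\frac{w_ew_f}{4d_c}\,b_eb_f^\top .$$

For $e=(u,c)$ and $f=(c,v)$, adding $\mu b_eb_f^\top$ moves weight $\mu$ from the path $u\to c\to v$ to the edge $u\to v$, which is discarded if $u=v$. Row and column sums remain zero. Every edge keeps at least half its weight, so $L^\sharp$ is a connected Eulerian Laplacian with $U_{L^\sharp}\succeq U_L/2$. If $(L\bar y)_F=0$, then $L^\sharp\bar y=L\bar y$. Hence $\operatorname{Sc}(L^\sharp)=\operatorname{Sc}(L)$.

*Sampling.* Let $V=((2U_L)^+)^{1/2}$ and $\hat b_e=Vb_e$, so that $\sum_ew_e\hat b_e\hat b_e^\top=\Pi$. Put $\theta=\xi^2/(C\log n)$. Using (F3), split each edge into at least $C\log n$ equal copies, so that each copy has $w_e\|\hat b_e\|_2^2\le\theta$. This needs $O(n/\theta+m\log n)$ copies.

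At each $c\in F$, every incoming copy $e$ draws an outgoing copy $f$ with probability $w_f/d_c$. Every outgoing copy $f$ likewise draws an incoming copy $e$ with probability $w_e/d_c$. The draws are independent. Each drawn pair adds $\mu b_eb_f^\top$ to $L$, where

$$\mu=\frac{w_ew_f}{4(w_e+w_f)} .$$

The result $L'$ has expectation $L^\sharp$.

Since $\mu\le\min\{w_e,w_f\}$, each summand $X=\mu\hat b_e\hat b_f^\top$ has norm at most $\theta$. Moreover

$$\sum\mathbb EXX^\top\preceq\theta\sum\mathbb E\,\mu\hat b_e\hat b_e^\top\preceq\theta\Pi ,$$

and the same bound holds for $X^\top X$. By (F4), $\|V(L'-L^\sharp)V\|\le\xi/4$ with high probability. As $2U_L\preceq4U_{L^\sharp}$, this gives $L'\approx_\xi L^\sharp$.

Consider an unsplit edge of weight $w$ and one of its endpoints in $F$. The weight removed from it at that endpoint is a sum of independent variables in $[0,w/(C\log n)]$, with mean $w/4$. By Chernoff's bound, all these sums lie in $[w/8,3w/8]$ with high probability. Then $L'$ is an Eulerian Laplacian with $U_{L'}\succeq U_L/4$. No diagonal entry increases, and $L'_{cc}\le\frac78L_{cc}$ for $c\in F$.

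*Iteration.* Perform $q=\lceil C\log(nW/\delta)\rceil$ rounds with $\xi=\delta/(100q)$. Each round applies (F2) with accuracy $\xi$ and then samples as above. Assumption (A1) holds throughout with parameter $5^qW$. Each round therefore costs $\widetilde O(m+n\delta^{-2})$ and leaves $\widetilde O(n\delta^{-2})$ edges.

By (14), the final matrix $L^*$ satisfies $\operatorname{Sc}(L^*)\approx_{\delta/2}\operatorname{Sc}(L)$. Its total degree on $F$ is at most $d:=nW(0.9)^q$.

Let $\widehat S$ result from merging all of $F$ into one vertex of $T$. Its entries differ from those of $L^*_{TT}$ by at most $4d$ in total. The matrix $L^*_{TT}-\operatorname{Sc}(L^*)$ is nonnegative, and its entries sum to $-\mathbf 1^\top L^*_{TF}\mathbf 1\le d$. Hence $\widehat S-\operatorname{Sc}(L^*)$ has zero row and column sums and norm at most $5d\le\delta/(2W)$.

For $x\perp\mathbf 1$, (A1) gives $x^\top\operatorname{Sc}(L)x=\bar x^\top L\bar x\ge\|x\|_2^2/W$. Therefore $\widehat S\approx_\delta\operatorname{Sc}(L)$. ∎

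**Proof of Lemma 4.** Call $z$ *good for $\beta$* if $(K+\beta I)^\top z$ has entries in $[3/2,5/2]$. Since $0\le(K+\beta I)^{-1}\le K^{-1}$, such a vector is positive with entries at most $3nW$. Bordering $\operatorname{diag}(z)(K+\beta I)$ then provides a solver for $K^\top+\beta I$.

For $\beta=4nW$, the vector $(2/\beta)\mathbf 1$ is good. To halve $\beta$, use

$$(K^\top+\tfrac\beta2I)^{-1}=\sum_{j\ge0}(\beta/2)^j(K^\top+\beta I)^{-j-1}.$$

Because $\beta\|(K+\beta I)^{-1}\|_\infty\le1$, the series converges geometrically. Applying its first $O(\log(nW))$ terms to $2\cdot\mathbf 1$ gives a vector good for $\beta/2$. After $O(\log(nW))$ halvings, $\beta\le1/(6nW)$, and then $K^\top z$ has entries in $[1,3]$. ∎

**Proof of Lemma 5.** (i) Let $g(x)$ be the probability that the walk from $x$ never hits $v$, and put $g=1$ at the border vertex. Then $g(v)=0$, and $A^\flat g$ vanishes on $S\setminus\{v\}$. So $g^\top A^\flat g$ is the border entry of $A^\flat g$, which is at most $\mathbf 1^\top A\mathbf 1$.

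On the other hand, $g^\top A^\flat g=\frac12\sum_ew_e(b_e^\top g)^2$. The Cauchy–Schwarz inequality along a path of heavy edges from $u$ to $v$ bounds this below by $\eta^{-2}g(u)^2\,\mathbf 1^\top A\mathbf 1$. Hence $g(u)\le\eta$. The same argument applies to $A^\top$.

(ii) Fix $c\in D$ and let $N=A^{-1}$. For $u\in D$, the ratio $N_{cu}/N_{cc}$ is the probability that the walk of $A^\top$ from $u$ hits $c$. It therefore lies in $[1-\eta,1]$.

Multiply row $u$ of both $K$ and $A$ by this ratio, for every $u\in D$. By (1), each of the four determinants changes by a factor in $[(1-\eta)^n,1]$. Hitting probabilities for the walk of $A$ are unchanged. After this rescaling, row $c$ of $N=A^{-1}$ is constant on $D$.

Run the walk on $G$ from $u\in D$, and stop it when it leaves $S$ or is killed by the diagonal part $A-K_{SS}$. Let $\nu_u$ be the law of its final position. Row $u$ of $NK_{S,\cdot}$ equals $e_u^\top-\nu_u^\top$, with the root coordinate omitted. Let $K_1$ be $K$ with its rows in $D$ replaced by these rows. Jacobi's identity gives

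$$\det K_1=\det N_{DD}\,\det K=\frac{\det A_{S\setminus D,S\setminus D}}{\det A}\,\det K. \tag{15}$$

By (i) and the strong Markov property, $\nu_u\ge(1-\eta)\nu_c$ and $\nu_c\ge(1-\eta)\nu_u$. Let $K_2$ be $K_1$ with every $\nu_u$ replaced by $\nu_c$. Both matrices are reduced Laplacians, so (1) gives $|\log(\det K_2/\det K_1)|\le2n\eta$.

In $K_2$, subtract row $c$ from the other rows of $D$, and add the other columns of $D$ to column $c$. Those other rows become unit vectors. Thus $\det K_2$ is the determinant of $K/D$ with row $c$ replaced by $e_c^\top-\bar\nu_c^\top$, where $\bar\nu_c$ collects the mass of $D$ at $c$.

Row $c$ of $N$ is constant on $D$, so it defines a row vector $y$ on the contracted set. This vector satisfies $y(A/D)=e_c^\top$. Combining the rows of $K/D$ with coefficients $y$ gives exactly $e_c^\top-\bar\nu_c^\top$. Hence

$$\det K_2=y_c\det(K/D)=\frac{\det A_{S\setminus D,S\setminus D}}{\det(A/D)}\,\det(K/D). \tag{16}$$

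Comparing (15) and (16) proves the claim with error $2n\eta$ for the rescaled matrices. Undoing the rescaling adds at most $4n\eta$. ∎

# References

van Aardenne-Ehrenfest, T. and de Bruijn, N. G. (1951). Circuits and trees in oriented linear graphs. *Simon Stevin* 28.

Ahmadinejad, A., Jambulapati, A., Saberi, A. and Sidford, A. (2019). Perron–Frobenius theory in nearly linear time. *SODA*.

Ahmadinejad, A., Kelner, J., Murtagh, J., Peebles, J., Sidford, A. and Vadhan, S. (2020). High-precision estimation of random walks in small space. *FOCS*.

Andersen, R., Chung, F. and Lang, K. (2006). Local graph partitioning using PageRank vectors. *FOCS*.

Charikar, M., Chen, K. and Farach-Colton, M. (2002). Finding frequent items in data streams. *ICALP*.

Chu, T., Gao, Y., Peng, R., Sachdeva, S., Sawlani, S. and Wang, J. (2018). Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. *FOCS*.

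Cohen, M. B., Kelner, J., Peebles, J., Peng, R., Sidford, A. and Vladu, A. (2016). Faster algorithms for computing the stationary distribution, simulating random walks, and more. *FOCS*.

Cohen, M. B., Kelner, J., Peebles, J., Peng, R., Rao, A. B., Sidford, A. and Vladu, A. (2017). Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. *STOC*.

Cohen, M. B., Kelner, J., Kyng, R., Peebles, J., Peng, R., Rao, A. B. and Sidford, A. (2018). Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. *FOCS*.

Cormode, G. and Muthukrishnan, S. (2005). What's hot and what's not: tracking most frequent items dynamically. *ACM Trans. Database Syst.* 30.

Durfee, D., Kyng, R., Peebles, J., Rao, A. B. and Sachdeva, S. (2017a). Sampling random spanning trees faster than matrix multiplication. *STOC*.

Durfee, D., Peebles, J., Peng, R. and Rao, A. B. (2017b). Determinant-preserving sparsification of SDDM matrices with applications to counting and sampling spanning trees. *FOCS*.

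Edmonds, J. (1967). Optimum branchings. *J. Res. Nat. Bur. Standards* 71B.

Guo, Z., Wang, W., Cai, T. T. and Li, H. (2016). Optimal estimation of co-heritability in high-dimensional linear models. arXiv:1605.07244.

Hutchinson, M. F. (1989). A stochastic estimator of the trace of the influence matrix for Laplacian smoothing splines. *Comm. Statist. Simulation Comput.* 18.

Kingsford, C., Schatz, M. C. and Pop, M. (2010). Assembly complexity of prokaryotic genomes using short reads. *BMC Bioinformatics* 11.

Kyng, R. and Sachdeva, S. (2016). Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. *FOCS*.

Li, R.-H. and Yang, Y. (2026). An $m+n^{3/2}$ algorithm for counting spanning trees by $\ell_1$-regularized resistance. arXiv:2609.03574.

Liu, Y. P., Peng, R. and Yang, J. (2025). Approximate spanning tree counting from uncorrelated edge sets. arXiv:2505.14666.

Meyer, R. A., Musco, C., Musco, C. and Woodruff, D. P. (2021). Hutch++: optimal stochastic trace estimation. *SOSA*.

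Peng, R. and Song, Z. (2022). Sparsified block elimination for directed Laplacians. *STOC*.

Simon, H. A. and Ando, A. (1961). Aggregation of variables in dynamic systems. *Econometrica* 29.

Spielman, D. A. and Srivastava, N. (2011). Graph sparsification by effective resistances. *SIAM J. Comput.* 40.

Trefethen, L. N. and Weideman, J. A. C. (2014). The exponentially convergent trapezoidal rule. *SIAM Rev.* 56.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.

Tutte, W. T. (1948). The dissection of equilateral triangles into equilateral triangles. *Proc. Cambridge Philos. Soc.* 44.
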